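\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}

\newcounter{Universal}
\newenvironment{Item}[1]{\refstepcounter{Universal}\par\vspace{1em}\noindent
{\bf(\theUniversal)}\ {\sc #1:}\ \it}{\par\vspace{0.5em}}
\newenvironment{Proof}{\par\noindent{\sc Proof:}\ }{\ $\blacksquare$\par\vspace{0.5em}}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\Slice}{\mathcal{S}}
\newcommand{\Kh}{\mathit{Kh}}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\symp}{\mathrm{symp}}

\title{Floer homotopy in nilpotent slices\\ and the Khovanov spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Symplectic Khovanov cohomology is the Floer cohomology of two
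Lagrangian submanifolds in a fibre of a nilpotent slice. For a knot, we single
out a framing of this Floer problem, and show that the resulting stable homotopy
type is unchanged by Markov moves. It has been expected that such a construction
would recover the Khovanov spectrum of Lipshitz and Sarkar. The main theorem
says that it does not. For the torus knot $T_{3,4}$, and for infinitely many
other knots, no framing produces even the same Steenrod squares. The obstruction
comes from an action of $SO(3)$ on the slice.
\end{abstract}

\section{Introduction}

Khovanov's groups $\Kh^{i,j}(\kappa)$ \cite{kh00} were defined combinatorially,
and it is natural to ask what they are the cohomology of. There are two
well-known answers. The first is due to Seidel and Smith \cite{ss06}. They
present $\kappa$ as the closure of a braid with $m$ strands and writhe $w$, and
construct two Lagrangian submanifolds $L,L'\cong(S^2)^m$ of an affine variety
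$Y$, which lies in a nilpotent slice of $\mathfrak{sl}_{2m}$. They proved that
\[
 \Kh^*_{\symp}(\kappa)=HF^{*+m+w}(L,L')
\]
is a link invariant, and conjectured that it is Khovanov homology graded by
$i-j$. Abouzaid and Smith established this over $\Q$ \cite{as19}. For Aganagic's
related model, LePage and Shende have obtained an isomorphism over $\Z$
\cite{lepage-shende}.

The second answer is due to Lipshitz and Sarkar \cite{ls1}, who construct finite
spectra $\X^j(\kappa)$ with $H^i(\X^j(\kappa))=\Kh^{i,j}(\kappa)$. These carry
more information than their cohomology groups. The basic example is the torus
knot $T_{3,4}$, for which $\Sq^2$ is nonzero \cite{ls2}. To match the symplectic
grading, set
\[
 \X_{\Kh}(\kappa)=\bigvee_j\Sigma^{-j}\X^j(\kappa).
\]

The construction in \cite{ls1} uses the machinery which Cohen, Jones and Segal
\cite{cjs} designed for turning Floer theories into spectra, but applies it to
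combinatorial substitutes for the moduli spaces. Following Large's work
\cite{large}, one can apply it to the actual spaces of holomorphic strips in
$Y$. This requires a \emph{framing}, which means a nullhomotopy of the
polarization class, and the outcome depends on that choice. Our first result
lifts the theorem of Seidel and Smith to spectra.

\begin{Item}{Theorem}\label{th:invariant}
If $\kappa$ is a knot, the pair $(L,L')$ has a distinguished framing. The
associated Floer homotopy type, desuspended $m+w$ times, depends only on
$\kappa$. It is a finite spectrum $\X_{\symp}(\kappa)$ whose cohomology is
$\Kh^*_{\symp}(\kappa)$.
\end{Item}

The expectation that the two answers coincide goes back to Lipshitz and Sarkar
\cite{ls1,ls4}. It is the homotopical version of the Seidel--Smith conjecture.
We state it in a weak form, which leaves the framing open.

\begin{Item}{Conjecture}\label{conj}
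For every knot $\kappa$ there are a braid presentation and a framing whose Floer
homotopy type is a suspension of $\X_{\Kh}(\kappa)$.
\end{Item}

\begin{Item}{Theorem}\label{th:main}
Conjecture \ref{conj} is false. Let $\kappa=T_{3,4}$, and choose any braid
presentation and any framing. As a graded module over the Steenrod algebra, the
mod $2$ cohomology of the Floer homotopy type is not isomorphic to that of any
suspension of $\X_{\Kh}(\kappa)$, or of its Spanier--Whitehead dual. The same
holds for infinitely many other knots.
\end{Item}

Including the dual makes the statement independent of conventions about mirror
images. Thus $\X_{\symp}$ is a knot invariant different from the Khovanov
spectrum, and the difference is visible in the very example which showed the
latter to be interesting. Theorem \ref{th:main} follows from a constraint which
holds for all knots. Write $\F=\Z/2$. The group $HF^*(L,L';\F)$ carries an
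operator $x$ of degree $2$, the action of the generator of any one of the
$S^2$ factors of $L$.

\begin{Item}{Theorem}\label{th:identity}
For every knot, braid presentation and framing, there are an endomorphism $\nu$
of $HF^*(L,L';\F)$ of degree $-2$, and a constant $\epsilon\in\F$, such that
\begin{align}
 & \nu x+x\nu=\mathrm{id}, \label{eq:one}\\
 & \nu\,\Sq^2+\Sq^2\nu+\Sq^1\nu\,\Sq^1=\epsilon\cdot\mathrm{id}. \label{eq:two}
\end{align}
\end{Item}

The source of these relations is symmetry. Points of the slice are tuples of
$2\times2$ matrices, and $PU(2)=SO(3)$ acts on them by simultaneous conjugation,
preserving $Y$, $L$ and $L'$. The operator $\nu$ is the action of the cycle
$\RP^2\subset SO(3)$, and \eqref{eq:two} is a Cartan formula.

Several of the ingredients have a history. Subgroups of this symmetry group
appear in \cite{ss10,sss17,hls}, and symmetries of the $\mathfrak{sl}_n$
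theories are studied in \cite{ahm}. An operator on mod $2$ Khovanov homology
satisfying \eqref{eq:one} was found by Shumakovitch \cite{shumakovitch}, and we
have borrowed his notation. The new point is the interaction with $\Sq^2$.

We should be clear about the scope of the results. The general theory of Floer
homotopy types is quoted from the literature, in the form given in Background
\ref{bg}. We do not obtain a combinatorial description of $\X_{\symp}$, and we
make no comparison at odd primes. The argument neither uses nor contradicts an
isomorphism between the integral cohomology groups of the two theories.

Sections \ref{sec:floer} and \ref{sec:rot} contain the general Floer theory.
Section \ref{sec:slice} applies it to nilpotent slices and proves Theorems
\ref{th:invariant} and \ref{th:identity}. Theorem \ref{th:main} is proved in
Section \ref{sec:compare}, without using Markov invariance. Cohomology has
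coefficients in $\F$ unless otherwise stated.

\section{Floer homotopy types}\label{sec:floer}

This section fixes the foundations, and derives the properties of Steenrod
squares that we need. These involve only moduli spaces of dimension at most one.

\subsection{Background}

Let $(M,\lambda)$ be a Liouville manifold of finite type, and $L,L'$ closed
connected exact Lagrangian submanifolds. Let $\PP$ be the space of paths from
$L$ to $L'$, with evaluation maps $ev_0,ev_1$. Parallel transport identifies the
complexifications of $ev_0^*TL$ and $ev_1^*TL'$. The difference of these bundles
is therefore classified by a map to the fibre of $BO\to BU$,
\[
 \rho:\PP\longrightarrow U/O,
\]
called the polarization class. A \emph{framing} $\phi$ is a homotopy class of
nullhomotopies of $\rho$. Since $\Omega(U/O)\simeq\Z\times BO$, any other framing
has the form $\phi+V$ with $V\in KO(\PP)$. A framing determines a grading and
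coherent orientations.

\begin{Item}{Background}\label{bg}
We use the following facts. For (i) and (ii) see \cite{cjs,large}, and the
further accounts in \cite{ps,ab,blakey}. For (iii) see
\cite{franks,cjs,cote-kartal} and \cite{floer}.

(i) For a regular Floer datum, the compactified spaces of trajectories are
manifolds with corners, and form a flow category. Their stable tangent bundles
are the index bundles of the linearized operators, which $\phi$ trivializes
coherently. Replacing $\phi$ by $\phi+V$ modifies the trivializations by parallel
transport in $V$ along the trajectories. The Pontryagin--Thom construction gives
a spectrum $X(L,L';\phi)$, with one cell for each generator, whose cellular
cochain complex is the Floer complex.

(ii) Continuation isomorphisms are induced by equivalences of spectra. Hence
$X(L,L';\phi)$ is invariant under changes of Floer datum, exact Lagrangian
isotopies, and isomorphisms of Liouville manifolds, provided that the framing is
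carried along.

(iii) Applied to a Morse--Smale function, the same construction yields the
suspension spectrum of the Conley index. Twisting the framing by a vector bundle
yields the corresponding Thom spectrum. For the zero-section $N\subset T^*N$ one
can identify Floer trajectories with Morse trajectories. There is thus a framing
$\phi_0$ with $X(N,N;\phi_0)\simeq\Sigma^\infty N_+$, and every other framing
gives the Thom spectrum of a virtual bundle over $N$.
\end{Item}

Some of the references describe framings by a stable real structure on $TM$,
together with nullhomotopies of the two Gauss maps. Only the induced
nullhomotopy of $\rho$ enters the construction. A reader who prefers that
narrower class may keep to it throughout, since our arguments never leave it.

We will also use the classical actions of $H^*(L)$ and $H^*(L')$ on Floer
cohomology. They agree on classes restricted from $M$, and they are compatible
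with the isomorphisms in (ii) and with the K\"unneth isomorphism.

\begin{Item}{Remark}\label{rem:kahler}
Several arguments in \cite{ss06} deform an exact K\"ahler form together with the
Lagrangian submanifolds, sometimes only inside a holomorphically convex open
set. This is covered by (ii). The maximum principle confines the strips to a
strictly pseudoconvex domain, and the flow category sees only the almost complex
structure and the boundary conditions there. Add to all the K\"ahler potentials
one plurisubharmonic function, which vanishes near the Lagrangian submanifolds
and is steep near the boundary. One then has a deformation of Liouville domains,
and Moser's argument applies.
\end{Item}

\subsection{Steenrod squares}

Let $X$ be the spectrum of a framed flow category, with skeleta $X^{(k)}$, and
consider
\[
 X\longrightarrow X/X^{(k-1)}\longleftarrow X^{(k+2)}/X^{(k-1)}.
\]
On cohomology the first map is onto in degree $k$ and bijective above that,
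while the second is injective in degrees $\le k+2$. So $\Sq^1$ and $\Sq^2$ of a
class of degree $k$ can be computed in the last spectrum. That spectrum is built
from the generators of degrees $k,k+1,k+2$ and the framed moduli spaces between
them, which have dimension at most one.

\begin{Item}{Lemma}\label{lem:twist}
(i) If $V$ has rank zero and $w_1(V)=w_2(V)=0$, then $\phi$ and $\phi+V$ give
the same $\Sq^1$ and $\Sq^2$.

(ii) Take a map $f:L\to S^2$, and let $x$ denote the action on $HF^*(L,L')$ of
the pullback of the generator of $H^2(S^2)$. Let $V$ be the pullback by
$f\circ ev_0$ of the generator of $\widetilde{KO}(S^2)=\Z/2$. Passing from
$\phi$ to $\phi+V$ preserves $\Sq^1$ and replaces $\Sq^2$ by $\Sq^2+x$.

(iii) The operator $x$ commutes with $\Sq^1$ and $\Sq^2$.
\end{Item}

\begin{Proof}
(i) The trajectories in moduli spaces of dimension at most one sweep out a
two-dimensional complex mapping to $\PP$. Over it $V$ is stably trivial, so the
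two systems of framings on these moduli spaces are homotopic.

(ii) Choose a generic $z\in S^2$, and trivialize $V$ away from the preimage of a
small disc around $z$. The generators and the rigid trajectories avoid this
preimage, so their framings do not change. The framing of a one-dimensional
moduli space changes by the generator of $\pi_1(O)$ once for each trajectory
whose $L$-boundary passes through $f^{-1}(z)$. Every such change adds the Hopf
map $\eta$ to the corresponding attaching map, hence adds $1$ to the
corresponding coefficient of $\Sq^2$. The count of these trajectories is the
definition of $x$.

(iii) Since $x$ is defined over $\Z$, it commutes with $\Sq^1$. Moreover
$x^2=0$. By (ii), the Adem relation $\Sq^2\Sq^2=\Sq^1\Sq^2\Sq^1$ remains valid
when $\Sq^2$ is replaced by $\Sq^2+x$. Subtracting the two relations gives
$\Sq^2x+x\,\Sq^2=0$.
\end{Proof}

\begin{Item}{Lemma}\label{lem:kunneth}
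Give $(L_1\times L_2,L_1'\times L_2')$ the product of two framings. Under the
K\"unneth isomorphism with $HF^*(L_1,L_1')\otimes HF^*(L_2,L_2')$, the operations
$\Sq^1$ and $\Sq^2$ obey the Cartan formula.
\end{Item}

\begin{Proof}
Use Floer data which are split on a compact set large enough to contain all the
strips. A trajectory in the product is then a pair of parametrized trajectories,
modulo simultaneous translation. Its linearized operator is the direct sum of
the two operators. The moduli spaces of dimension at most one consist of
\begin{itemize}\itemsep0em
\item those of either factor, paired with a constant trajectory in the other;
\item for each pair of rigid trajectories, an interval which records their
relative translation.
\end{itemize}
Their framings are direct sums of the framings of the factors. This recipe
depends only on the two framed flow categories, and it also describes the sum of
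two Morse functions.

Take cocycles $a_1,a_2$ of degrees $k_1,k_2$. In computing the squares of
$a_1\otimes a_2$, we may discard all generators whose $i$-th component has degree
less than $k_i$ for some $i$, since they span a subspectrum. We may also discard
those of total degree greater than $k_1+k_2+2$. So only the part $\mathcal C_i$
of the $i$-th flow category in degrees $k_i,k_i+1,k_i+2$ is relevant.

After a large shift of degrees, $\mathcal C_i$ is the flow category of a Morse
function. Namely, thicken the CW complex defined by $\mathcal C_i$ to a
handlebody in a Euclidean space of high dimension, with one handle for each
cell. The attaching maps are Pontryagin--Thom collapses, so the attaching
spheres meet the belt spheres in the given framed manifolds. It is therefore
enough to prove the formula for Morse functions. In that case it follows from
Background \ref{bg}(iii), because the Conley index of a sum is the smash product
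of the two indices.
\end{Proof}

\section{Rotational symmetry}\label{sec:rot}

From now on $G=SO(3)$, and we write $H^*(G)=\F[\alpha]/\alpha^4$. The circle
bundle $G\to S^2$ has Euler number $\pm2$, so the generator $x\in H^2(S^2)$ pulls
back to $\alpha^2$. Consequently, the action map $S^2\times G\to S^2$ induces
\begin{equation}\label{eq:coaction}
 x\longmapsto x\otimes1+1\otimes\alpha^2.
\end{equation}

\begin{Item}{Example}\label{ex:space}
Let $Z$ be a $G$-space with an equivariant map to $S^2$. Pull $a\in H^*(Z)$ back
along the action map, and let $\nu(a)$ be the coefficient of $\alpha^2$. Then
\eqref{eq:one} follows from \eqref{eq:coaction}, and \eqref{eq:two}, with
$\epsilon=0$, follows from the naturality of Steenrod squares.
\end{Item}

To imitate this in Floer theory, we encode the action in a single
symplectomorphism of $M\times T^*G$, using the standard shear by the moment map.
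This avoids both equivariant transversality and equivariant framings.

\begin{Item}{Proposition}\label{prop:rot}
Suppose that $G$ acts on $M$, preserving $\lambda$, $L$ and $L'$. Let
$f:L\to S^2$ be an equivariant map, and $x$ the associated operator on
$H=HF^*(L,L')$. Assume that $\PP$ is connected with $H^1(\PP)=0$, and that $H$
has nonzero Euler characteristic. Then for every framing $\phi$ there are $\nu$
and $\epsilon$ satisfying \eqref{eq:one} and \eqref{eq:two}.
\end{Item}

\begin{Proof}
Let $\mu:M\to\mathfrak g^*$ be the moment map obtained by evaluating $\lambda$
on the generating vector fields. These fields are tangent to $L$, so $\mu|L$ is
constant. Its value is fixed by the coadjoint action, hence is zero. The same
applies to $L'$.

Choose a smooth map $\gamma:G\to G$ which is homotopic to the identity and sends
a neighbourhood of $e$ to $e$. Define a diffeomorphism of $M\times T^*G$ by
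\[
 \Phi(y,q,p)=\bigl(\gamma(q)y,\;q,\;p-\langle\mu(y),\gamma^{-1}d\gamma\rangle\bigr).
\]
The pullback of $\lambda$ by $(y,q)\mapsto\gamma(q)y$ is
$\lambda+\langle\mu,\gamma^{-1}d\gamma\rangle$. Hence $\Phi$ preserves the
Liouville form $\lambda+p\,dq$. It also preserves $L\times G$ and $L'\times G$,
on which it acts by $(y,q)\mapsto(\gamma(q)y,q)$.

The path space of this new pair is homotopy equivalent to $\PP\times G$. Write
\[
 \Phi^*(\phi\times\phi_0)=(\phi\times\phi_0)+V,\qquad V\in KO(\PP\times G).
\]
Since $\Phi$ is the identity for $q$ near $e$, the restriction of $V$ to
$\PP\times\{e\}$ vanishes. In particular $V$ has rank zero. By the assumptions on
$\PP$, the classes $w_1(V)$ and $w_2(V)$ are pulled back from $G$. Lemma
\ref{lem:twist}(i) therefore allows us, when computing $\Sq^1$ and $\Sq^2$, to
replace $V$ by the pullback of its restriction to $\{point\}\times G$.

Now apply Lemma \ref{lem:kunneth} and Background \ref{bg}(iii). The framing
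$\phi\times\phi_0$ gives the module $H\otimes H^*(G)$. The pulled back framing
gives $H\otimes H^*(G)U$, where $U$ is a Thom class of degree zero, with
\[
 \Sq^1U=\delta\alpha U,\qquad \Sq^2U=\epsilon\alpha^2U
\]
for some $\delta,\epsilon\in\F$. Pullback by $\Phi$, followed by continuation to
split Floer data, is an isomorphism
\[
 \Psi:H\otimes H^*(G)\longrightarrow H\otimes H^*(G)U.
\]
It commutes with $\Sq^1$ and $\Sq^2$ by Background \ref{bg}(ii). It intertwines
the action of any $h\in H^*(L\times G)$ with that of $\Phi^*h$. Thus it commutes
with $\alpha$, and \eqref{eq:coaction} gives $\Psi x=(x+\alpha^2)\Psi$. Expand
\[
 \Psi(a\otimes1)=\sum_{i=0}^3u_i(a)\otimes\alpha^iU.
\]
Reducing modulo $\alpha$ shows that $u_0$ is invertible and commutes with $x$,
$\Sq^1$ and $\Sq^2$. After composing $\Psi$ with $u_0^{-1}\otimes1$, we may assume
that $u_0=\mathrm{id}$.

The coefficient of $\alpha$ in $\Psi\Sq^1=\Sq^1\Psi$ reads
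$u_1\Sq^1+\Sq^1u_1=\delta\cdot\mathrm{id}$. If $\delta=1$, the complex
$(H,\Sq^1)$ is acyclic, which contradicts the assumption on the Euler
characteristic. So $\delta=0$. The coefficients of $\alpha^2$ in the three
commutation relations are then
\begin{align*}
 u_2x&=xu_2+\mathrm{id},\\
 u_2\Sq^1&=\Sq^1u_2+u_1,\\
 u_2\Sq^2&=\Sq^2u_2+\Sq^1u_1+\epsilon\cdot\mathrm{id}.
\end{align*}
Put $\nu=u_2$. The second equation gives $\Sq^1u_1=\Sq^1\nu\,\Sq^1$, and the other
two become \eqref{eq:one} and \eqref{eq:two}.
\end{Proof}

\section{The nilpotent slice}\label{sec:slice}

We now check the hypotheses of Proposition \ref{prop:rot} for the manifolds of
Seidel and Smith, and then use the constant $\epsilon$ to select a framing.

\subsection{Eigenlines}

We recall what is needed from \cite[Sections 3 and 5]{ss06}. The slice $\Slice_m$
consists of the matrices
\[
 y=\begin{pmatrix} y_1&1&&\\ y_2&&\ddots&\\ \vdots&&&1\\ y_m&&&0\end{pmatrix}
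\]
with $2\times2$ blocks, where $y_1$ has trace zero. An eigenvector of $y$ is
determined by its first two coordinates. The matrices with two-dimensional
kernel are those with $y_m=0$, and restriction to $\C^{2m-2}$ identifies them
with $\Slice_{m-1}$. Fixing pairwise distinct eigenvalues $\mu_1,\dots,\mu_{2m}$
cuts out the smooth affine variety $Y\subset\Slice_m$.

A crossingless matching $\wp$ of the eigenvalues determines a Lagrangian
submanifold $L_\wp\cong(S^2)^m$, by induction on $m$. One brings the endpoints of
an arc together at $0$, and places the submanifold associated with the remaining
arcs in the singular locus $\{y_m=0\}$ of that fibre. Its relative vanishing
cycle, which is an $S^2$-bundle over it, is carried back to $Y$ by parallel
transport. In the definition of $\Kh_{\symp}$ one takes $L=L_\wp$ for a standard
matching, and $L'$ is the image of $L$ under the monodromy of the braid. It is
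isotopic to $L_{\wp'}$, where $\wp'$ is the image of $\wp$. The braid closure is
a knot exactly when $\wp$ and $\wp'$ together join the $2m$ points into a single
cycle, and we assume this from now on.

Projecting the $\mu_a$-eigenline to the first two coordinates defines a map
\[
 \pi_a:Y\longrightarrow\CP^1=S^2.
\]
Let $x_a\in H^2(Y)$ be the pullback of the generator, which is the mod $2$ Chern
class of the eigenline. Clearly $x_1+\dots+x_{2m}=0$.

\begin{Item}{Lemma}\label{lem:eigen}
If $\{a,b\}$ is an arc of $\wp$, then $\pi_b|L_\wp$ is homotopic to the
composition of $\pi_a|L_\wp$ with the antipodal map. Selecting one endpoint of
each arc gives a homotopy equivalence $(\pi_a):L_\wp\to(S^2)^m$.
\end{Item}

\begin{Proof}
The maps $\pi_a$ vary continuously with the eigenvalues, so both statements are
preserved by parallel transport. We may therefore suppose that $\mu_a,\mu_b$ are
close to $0$, and that $L_\wp$ is a small sphere bundle over the submanifold
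$L_{\bar\wp}$ of the singular locus. The sum of the two eigenlines is then close
to the two-dimensional kernel of a singular matrix, which projects isomorphically
onto $\C^2$. Hence $\pi_a\neq\pi_b$ everywhere on $L_\wp$, and the first claim
follows for this arc.

A fibre of the sphere bundle is the vanishing cycle of the local model
$\det:\mathfrak{sl}_2\to\C$, on which the eigenline map has degree $\pm1$. The
other maps $\pi_c$ extend to the singular locus, where they agree with the
corresponding maps for $\Slice_{m-1}$. Both claims now follow by induction, the
second by comparing the homotopy sequences of the two fibrations.
\end{Proof}

\begin{Item}{Lemma}\label{lem:paths}
(i) $\PP$ is connected and $H^1(\PP)=0$.
(ii) Up to homotopy, both $ev_0:\PP\to L$ and $ev_1:\PP\to L'$ factor through
$\pi_1\circ ev_0:\PP\to S^2$.
(iii) All the $x_a$ act on $HF^*(L,L')$ by the same operator $x$.
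\end{Item}

\begin{Proof}
The manifold $Y$ is homotopy equivalent to the $(m,m)$ Springer fibre
\cite[Section 5.1]{ss06}. The integral cohomology of that space is torsion free
and generated by the Chern classes of the eigenlines \cite{kh04}. It is a union
of products of two-spheres, all of whose intersections are nonempty products of
two-spheres \cite{wehrli}. Hence it is simply connected.

It follows that $\PP$ is connected, with fundamental group the cokernel of
$H_2(L;\Z)\oplus H_2(L';\Z)\to H_2(Y;\Z)$. So $H^1(\PP)$ is the kernel of
$H^2(Y)\to H^2(L)\oplus H^2(L')$. By Lemma \ref{lem:eigen}, a class $\sum c_ax_a$
lies in this kernel only if $c_a=c_b$ for every arc $\{a,b\}$ of $\wp$ or $\wp'$.
Then all the $c_a$ are equal, and the class is zero. This proves (i).

On $\PP$ one has $\pi_a\circ ev_0\simeq\pi_a\circ ev_1$. Going around the cycle
formed by $\wp$ and $\wp'$, we find that all these maps are homotopic, up to
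composition with the antipodal map. Together with the second part of Lemma
\ref{lem:eigen}, this gives (ii). For (iii), note that if $\{a,b\}$ is an arc of
either matching, then $x_a+x_b$ restricts to zero on $L$ or on $L'$.
\end{Proof}

\subsection{The action}

The group $G=PU(2)$ acts on $\Slice_m$ by conjugating all the blocks. This
preserves eigenvalues and the subspace $\Slice_{m-1}$, and commutes with the
contracting $\C^*$-action on the slice. The maps $\pi_a$ are equivariant.

The K\"ahler potential $\psi$ used in \cite[Section 5.1]{ss06} is not invariant,
so we replace it by its average over $G$. Parallel transport requires two
properties of the potential. The first is asymptotic homogeneity for the
$\C^*$-action, which clearly survives averaging and convex combination. The
second is an inequality $|d\psi(v)|^2\le C\psi\,\|v\|^2$ outside a compact set,
with the norm defined by $\psi$ itself. That survives by the Cauchy--Schwarz
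inequality, since $\|v\|^2$ is linear in $\psi$. We may therefore interpolate
linearly between the two potentials, and by Remark \ref{rem:kahler} this does not
affect Floer homotopy types.

For the averaged potential, the Liouville form, the rescaled parallel transport
maps, and the gradient flows defining the relative vanishing cycles are all
compatible with $G$. By induction $L_\wp$ is invariant, and so is its monodromy
image.

\vspace{0.5em}\noindent{\sc Proof of Theorem \ref{th:identity}:}
By the theorem of Abouzaid and Smith \cite{as19}, the Euler characteristic of
$HF^*(L,L')$ is, up to sign, the value at $q=-1$ of the unnormalized Jones
polynomial. For a knot this is $\pm2$. In view of Lemma \ref{lem:paths},
Proposition \ref{prop:rot} applies with $f=\pi_1|L$.\ $\blacksquare$

\begin{Item}{Lemma}\label{lem:epsilon}
The constant $\epsilon$ is determined by the operators $x,\Sq^1,\Sq^2$ on
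$H=HF^*(L,L')$. It changes by $1$ when $\Sq^2$ is replaced by $\Sq^2+x$.
\end{Item}

\begin{Proof}
From \eqref{eq:one} and $x^2=0$ we get $\ker x=xH$. So the Euler characteristic of
$H$ is twice that of $xH$, and $xH$ has odd dimension. Suppose that
$(\nu,\epsilon)$ and $(\nu',\epsilon')$ are two solutions, and put $D=\nu+\nu'$.
Then $D$ commutes with $x$, and
\[
 D\,\Sq^2+\Sq^2D+\Sq^1D\,\Sq^1=(\epsilon+\epsilon')\cdot\mathrm{id}.
\]
By Lemma \ref{lem:twist}(iii), each of $D,\Sq^1,\Sq^2$ preserves $xH$. The left
hand side has trace zero on that subspace, because $\Sq^1\Sq^1=0$. Hence
$\epsilon=\epsilon'$. The second statement follows by adding \eqref{eq:one} to
\eqref{eq:two}.
\end{Proof}

\subsection{Definition of the invariant}

Since $Y$ is a regular fibre of a map between affine spaces, $TY$ has a stable
unitary trivialization. This is unique up to homotopy, because $K^{-1}(Y)=0$. It
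defines Gauss maps from $L$ and $L'$ to $U/O$. These lift to $U$, as $(S^2)^m$ is
stably parallelizable, and they are nullhomotopic, as $K^{-1}((S^2)^m)=0$. Call a
framing \emph{standard} if it is induced by nullhomotopies of the two Gauss maps,
and gives the absolute grading of \cite[Section 6.1]{ss06}.

Two standard framings differ by an element in the image of
\[
 \widetilde{KO}(L)\oplus\widetilde{KO}(L')\longrightarrow KO(\PP).
\]
By Lemma \ref{lem:paths}(ii), that image is the pullback of
$\widetilde{KO}(S^2)=\Z/2$. By Lemmas \ref{lem:twist}(ii) and \ref{lem:epsilon},
twisting by the generator changes $\epsilon$. So there are exactly two standard
framings, and exactly one of them has $\epsilon=0$.

\begin{Item}{Definition}
Let $\phi$ be the standard framing with $\epsilon=0$, and set
\[
 \X_{\symp}(\kappa)=\Sigma^{-m-w}X(L,L';\phi).
\]
\end{Item}

For the one-strand presentation of the unknot, this is
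$\Sigma^{-1}\Sigma^\infty S^2_+$.

\subsection{Markov moves}

To prove Theorem \ref{th:invariant}, it is enough to lift each isomorphism in the
invariance proof of \cite{ss06} to an equivalence of spectra, in such a way that
standard framings correspond and the operator $x$ is preserved. Lemma
\ref{lem:epsilon} then shows that the distinguished framings correspond.

Independence of the auxiliary choices, and invariance under the first Markov
move, are obtained in \cite[Section 5.3]{ss06} from deformations of the K\"ahler
form, Lagrangian isotopies and monodromy symplectomorphisms. All of these induce
equivalences, by Background \ref{bg}(ii) and Remark \ref{rem:kahler}. They take
standard framings to standard framings, because the stable trivialization of
$TY$ is unique up to homotopy. They preserve $x$, which is the only nonzero
operator arising from $H^2(Y)$.

For the second Markov move, of either sign, write $\bar Y,\bar L,\bar L'$ for the
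data of the braid with $m-1$ strands. After further deformations and isotopies,
\cite[Sections 4.5 and 5.4]{ss06} arrives at the following situation.
\begin{itemize}\itemsep0em
\item A large Stein subdomain of $\bar Y$ is a complex submanifold of $Y$, which
meets $L$ and $L'$ in $\bar L$ and $\bar L'$. Its normal bundle is
$\FF^{-2}\oplus\FF^2$, where $\FF$ is a line subbundle of the trivial
$\C^2$-bundle, equipped with a hermitian metric.
\item In terms of the normal coordinates $(b,c)$, the normal parts of $TL$ and
$TL'$ are $\Lambda_\theta=\{c=e^{i\theta}\bar b\}$ and $\Lambda_{\theta'}$, for
constants with $e^{i\theta}\neq e^{i\theta'}$.
\item For a suitable almost complex structure, all intersection points and
Floer trajectories lie in $\bar Y$, and are regular there. The linearized
operator splits, and its normal summand is the $\bar\partial$-operator induced
by a unitary connection on $\FF$.
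\end{itemize}

It remains to compare the framings. Consider the normal operator for an
arbitrary unitary connection over the strip, asymptotically trivial at the ends.
If $(b,c)$ lies in its kernel, then $bc$ is a holomorphic function which tends to
zero at the ends, and whose boundary values lie on two rays from the origin. By
the open mapping theorem $bc=0$. Since $|b|=|c|$ on the boundary, both sections
vanish there, and hence everywhere.

Trivialize $\FF$ by parallel transport along each path in $\PP$. The remaining
ambiguity is a circle action which preserves $\Lambda_\theta$ and
$\Lambda_{\theta'}$. In this trivialization the boundary conditions are constant
and transverse, so the normal operator has index zero, and is therefore
invertible. It remains invertible as the connection form is scaled to zero. Thus
the normal part of the polarization class is constant, and the induced framing
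of the normal index bundle is the obvious one of the zero bundle. We conclude
that the two flow categories coincide (the gluing constructions can be carried
out inside $\bar Y$). A framing $\phi$ for $(L,L')$ induces the same framings on
the moduli spaces as its restriction $\bar\phi$ to $(\bar L,\bar L')$, up to a
shift of degrees.

Finally, the normal bundle is the complexification of $\Lambda_0$, which is the
real bundle underlying $\FF^2$. Since $\FF$ is pulled back from $\CP^1$, this real
bundle is stably trivial. Choose a stable trivialization, and subtract its
complexification from the trivialization of $TY$ to get one of $T\bar Y$. With
these choices the Gauss maps of $L,L'$ restrict to those of $\bar L,\bar L'$, up
to constant summands, and their nullhomotopies restrict as well. So if $\phi$ is
standard, then $\bar\phi$ is standard after the shift of degrees, which by
\cite[Section 6.1]{ss06} equals the change in $m+w$. The identification preserves
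$x$, since the class $x_a$ of an eigenvalue not involved in the move restricts to
the corresponding class on $\bar Y$. This completes the proof of Theorem
\ref{th:invariant}.

\section{Comparison with the Khovanov spectrum}\label{sec:compare}

What remains is algebra. We show that the Steenrod squares of Lipshitz and Sarkar
are incompatible with \eqref{eq:one} and \eqref{eq:two}.

\subsection{The torus knot $T_{3,4}$}

The integral Khovanov homology of the positive torus knot $T_{3,4}$ is $\Z$ in the
bidegrees
\[
 (0,5),\ (0,7),\ (2,9),\ (3,13),\ (4,11),\ (4,13),\ (5,15),\ (5,17),
\]
is $\Z/2$ in bidegree $(3,11)$, and vanishes otherwise. Its mod $2$ homology
therefore has ten generators. Arranged by the degree $k=i-j$, they are
\[
\begin{array}{c|cccccc}
 k & -12 & -10 & -9 & -8 & -7 & -5\\ \hline
 (i,j) & (5,17) & (3,13) & (2,11) & (3,11) & (4,11) & (0,5)\\
       &        & (5,15) & (4,13) &        & (2,9)  & \\
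       &        &        &        &        & (0,7)  &
\end{array}
\]
Lipshitz and Sarkar \cite{ls2} proved that
\[
 \Sq^2:\Kh^{2,11}(T_{3,4};\F)\longrightarrow\Kh^{4,11}(T_{3,4};\F)
\]
is nonzero. Since their operations preserve $j$, the table shows that this is
the only nonzero component of $\Sq^2$. Hence $H=H^*(\X_{\Kh}(T_{3,4}))$ satisfies
the hypotheses of the following statement.

\begin{Item}{Lemma}\label{lem:algebra}
Let $H$ be a graded module over the Steenrod algebra with
$H^{-14}=H^{-11}=H^{-6}=0$. Suppose that $\Sq^2$ vanishes on $H^{-12}$ and
$H^{-7}$, but not on $H^{-9}$. Then there are no operators $x,\nu$ of degrees
$2,-2$ satisfying \eqref{eq:one} and \eqref{eq:two}, for either value of
$\epsilon$, provided that $H^{-12}\neq0$.
\end{Item}

\begin{Proof}
On $H^{-12}$ each of $\nu$, $\Sq^1$, $\Sq^2$ vanishes, so \eqref{eq:two} forces
$\epsilon=0$. Now take $a\in H^{-9}$. We have $\nu a\in H^{-11}=0$, so
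\eqref{eq:one} gives $a=\nu c$, where $c=xa\in H^{-7}$. Both $\Sq^1c$ and
$\Sq^2c$ are zero. By \eqref{eq:two},
\[
 \Sq^2a=\Sq^2\nu c=\nu\,\Sq^2c+\Sq^1\nu\,\Sq^1c=0,
\]
contrary to the assumption.
\end{Proof}

The existence of $x$ and $\nu$ is unaffected by a shift of degrees. It is also
unaffected by duality. Indeed, the antipode of the Steenrod algebra fixes $\Sq^1$
and $\Sq^2$, so they act on the dual module by their transposes, and the
relations \eqref{eq:one}, \eqref{eq:two} are invariant under transposition.
Together with Theorem \ref{th:identity}, this proves Theorem \ref{th:main} for
$T_{3,4}$.

\subsection{Infinitely many knots}

Take the split union of $T_{3,4}$ and an unknot, and join the components by a
nontrivial band. Let $\kappa_n$ be the knot obtained after adding $n$ full twists
to the band. Wang \cite{wang} proved that the $\kappa_n$ are pairwise distinct,
and that
\[
 \Kh(\kappa_n;\F)\cong\Kh(T_{3,4};\F)\oplus B\{2n,4n\},
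\]
where $B$ is a finite-dimensional bigraded space independent of $n$, and the
braces denote a shift of bidegree. For large $|n|$, the second summand vanishes in
the range $-14\le i-j\le-5$.

There is a ribbon concordance from $T_{3,4}$ to $\kappa_n$ \cite{miyazaki}. The
induced map on Khovanov homology preserves bidegrees and is injective
\cite{levine-zemke}, and it commutes with Steenrod squares \cite{ls3}. For large
$|n|$ it is therefore an isomorphism in the range above, and Lemma
\ref{lem:algebra} applies to $\X_{\Kh}(\kappa_n)$. This completes the proof of
Theorem \ref{th:main}.

\subsection{Knots of width two}

So far we have allowed arbitrary isomorphisms. A natural comparison should also
take $x$ to the basepoint operator on Khovanov homology, which we denote by the
same letter. With that requirement, the obstruction applies to a much larger
class of knots.

\begin{Item}{Proposition}
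Let $\kappa$ be a knot whose reduced mod $2$ Khovanov homology lies on two
adjacent diagonals. Suppose that, for some framing, there is an isomorphism
$HF^*(L,L')\cong\Kh(\kappa;\F)$ which respects $x$, $\Sq^1$ and $\Sq^2$. Then
$\Sq^2$ vanishes on the kernel of $\Sq^1$, and takes values in the image of
$\Sq^1$. In particular, no suspension of $\CP^2$, $\RP^5/\RP^2$ or $\RP^4/\RP^1$
is a wedge summand of $\X_{\Kh}(\kappa)$.
\end{Item}

\begin{Proof}
By \cite{shumakovitch}, $H=\Kh(\kappa;\F)$ is free over $\F[x]/x^2$, and $xH$ is a
copy of the reduced homology. So $H$ lies on three adjacent diagonals, and $xH$
on the lower two. As $\Sq^2$ moves down two diagonals, it vanishes on $xH$.
Relation \eqref{eq:two} then says that
\[
 \epsilon c=\Sq^2\nu c+\Sq^1\nu\,\Sq^1c\qquad\text{for }c\in xH.
\]
Choose a nonzero $c$ in the lowest homological degree of $H$. The right hand side
has no component in that degree, so $\epsilon=0$. For any $a\in H$ we now find
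\[
 \Sq^2a=\Sq^2(x\nu a+\nu xa)=\Sq^1\nu\,\Sq^1xa=\Sq^1\nu x\,\Sq^1a,
\]
which proves both assertions about $\Sq^2$. Each of the three spaces listed
violates at least one of them.
\end{Proof}

Summands of the last two types occur frequently in the tables of \cite{ls2}.

\section{Concluding remarks}

The observations in this section are not needed for the proofs.

\begin{Item}{Remark}
There is an informal way to see why $T_{3,4}$ fails. The essential loop in $SO(3)$
should give a map $\Sigma X\to X$ of order two. On cohomology it is the operator
$u_1=\nu\,\Sq^1+\Sq^1\nu$, which sends the class $c$ in the proof of Lemma
\ref{lem:algebra} to $\Sq^1a$. The torsion class in bidegree $(3,11)$ should
therefore lift to a stable cohomotopy class of order two. However,
$\X^{11}(T_{3,4})$ is a shift of $\RP^5/\RP^2$, and there the lifts of the middle
cohomology class have order four. The trefoil presents no such difficulty. Its
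torsion comes from the intersection component $\RP^3$ found in
\cite[Section 6.3]{ss06}, whose cohomology is covered by Example \ref{ex:space}.
\end{Item}

\begin{Item}{Remark}
The meaning of the word framing matters in Theorem \ref{th:main}. We allow all
nullhomotopies of the polarization class, as in \cite{cjs}. We do not allow ad
hoc changes to the framings of individual moduli spaces for one particular Floer
datum.
\end{Item}

\begin{Item}{Remark}
It remains to find a combinatorial model for $\X_{\symp}$. In \cite{ls1} the two
labels of a circle contribute cells of the same dimension, and the quantum
grading is formal. In Floer theory they are the two cells of an actual
two-sphere, and permuting such spheres is not homotopically innocuous. Sarkar,
Scaduto and Stoffregen \cite{sss20} construct variants of the Khovanov spectrum
in which the signs of odd Khovanov homology act by reflections in several
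coordinates. Their variant with two coordinates has the usual Khovanov homology,
and seems a reasonable candidate, at least as far as $\Sq^2$ is concerned. We
have not proved this.
\end{Item}

\end{document}
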